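\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\renewcommand{\thesubsection}{\thesection\Alph{subsection}}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{eg}[equation]{Example}
\newcommand{\step}[2]{\medskip\noindent\emph{Step #1. #2}}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bs}{\backslash}
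\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Rrank}{\operatorname{\R\text{-}rank}}

\begin{document}

\title[Compact extensions of homogeneous actions]{Compact extensions of
higher-rank homogeneous actions are homogeneous}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G=\SL(3,\R)$, or any connected semisimple Lie group of real rank at
least two with no compact factors. Suppose $G$ acts irreducibly by
translations on a finite-volume homogeneous space $M=\Lambda\bs H$, and the
action lifts ergodically to a principal bundle~$P$ with compact Lie structure
group. Witte and Zimmer proved that $P$ is homogeneous if it is smooth and
has an invariant connection. We show that neither assumption is needed: every
measurable such bundle is homogeneous. If $M$ is compact and $P$ is smooth,
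then an invariant connection exists automatically. Both conclusions fail for
$\SO(n,1)$ and $\SU(n,1)$.
\end{abstract}

\keywords{ergodic action, principal bundle, Borel cocycle, superrigidity,
spectral gap}

\maketitle

\section{Introduction}

Zimmer's Cocycle Superrigidity Theorem \cite[Thm.~5.2.5]{Z84} classifies
equivariant principal bundles over ergodic actions of higher-rank groups,
provided the structure group is semisimple with no compact factors. It gives
no information when the structure group is compact. Witte and Zimmer
\cite{WZ} observed that every compact Lie group occurs over some base, and
asked what can occur over a given one.

Throughout, $G$ is a connected semisimple Lie group with no compact factors,
and $H$ is a connected Lie group. We fix a continuous homomorphism $G\to H$
and omit it from the notation. Groups act on spaces on the right.

\begin{defn}
\begin{itemize}
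\item A \emph{standard $G$-space} is a space $M=\Lambda\bs H/C$, where
$\Lambda$ is a lattice in~$H$ and $C$ is a compact subgroup
centralizing~$G$.
\item A \emph{measurable principal $K$-bundle} over a $G$-space~$M$ is a skew
product $M\times_\alpha K$, with action $(x,k)g=(xg,k\,\alpha(x,g))$, where
$\alpha\colon M\times G\to K$ is a Borel cocycle.
\item A probability-preserving $G$-action has \emph{higher rank} if either
$\Rrank G\ge2$ and every simple factor of~$G$ is ergodic, or $G$ is ergodic
and every simple factor has real rank at least two.
\end{itemize}
\end{defn}

In particular, every irreducible action of a group with $\Rrank G\ge 2$ has
higher rank.

The main result of \cite[\S3]{WZ} is that an ergodic \emph{smooth} principal
$K$-bundle over a standard $G$-space is again standard, \emph{if it has a
$G$-invariant connection}. The problems in \cite[\S\S1--2]{WZ} ask, for
irreducible actions with $\Rrank G\ge2$, what happens without a connection,
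and what happens for Borel cocycles. We solve both problems for standard
$G$-spaces.

\begin{thm}\label{main}
Suppose
\begin{itemize}
\item $M=\Lambda\bs H/C$ is a standard $G$-space, with $C$ acting freely on
$\Lambda\bs H$,
\item the action of~$G$ on $\Lambda\bs H$ has higher rank,
\item $K$ is a compact Lie group, and
\item $P$ is a measurable principal $K$-bundle over~$M$, on which $G$ is
ergodic.
\end{itemize}
Then there exist
\begin{itemize}
\item a Lie group~$H'$ and a continuous surjection $H'\to H$ with compact
kernel,
\item a lattice $\Lambda'$ in~$H'$ that maps isomorphically onto~$\Lambda$,
\item a lift $G\to H'$ that centralizes the preimage $K'$ of~$C$, and
\item a closed normal subgroup $C'$ of~$K'$, with $K'/C'\cong K$,
\end{itemize}
such that $P$ is $G$-equivariantly isomorphic to $\Lambda'\bs H'/C'$, as a
measurable principal $K$-bundle over~$M$.

If $M$ is compact, and both $P$ and the action on it are smooth, then the
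isomorphism is smooth, and $P$ has a $G$-invariant connection.
\end{thm}

Bundles that are not ergodic are covered by Rem.~\ref{nonergodic}.
Theorem~\ref{main} comes from an extension theorem in which the base need not
be homogeneous. We say that a group has a \emph{spectral gap on~$X$} if it
has no almost invariant vectors in the space $L^2_0(X)$ of functions with
integral zero.

\begin{thm}\label{extend}
Suppose
\begin{itemize}
\item $H$ acts on a standard Borel probability space~$X$, preserving the
measure,
\item $\Rrank G\ge2$, and $G$ is ergodic on~$X$,
\item for each simple factor~$G_i$ of real rank one, the product~$G^i$ of the
other simple factors has a spectral gap on~$X$,
\item $K$ is a compact Lie group, with center~$Z$, and
\item $\alpha\colon X\times G\to K$ is a Borel cocycle, such that
$X\times_\alpha K$ is ergodic.
\end{itemize}
Then there are a central extension of Lie groups $1\to Z\to\hat H\to H\to1$,
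a lift $G\to\hat H$, and a Borel cocycle $\beta\colon X\times\hat H\to K$
that restricts to~$\alpha$ on~$G$ and satisfies $\beta(x,z)=z$ for $z\in Z$.
\end{thm}

\begin{cor}\label{super}
Suppose the action of~$G$ on $X=\Lambda\bs H$ has higher rank,
$H^2(\fh,\R)=0$, and $\pi_1(G)\to\pi_1(H)$ is onto. Then every Borel cocycle
from $X\times G$ to a compact Lie group~$K$ is cohomologous to the cocycle of
the flat bundle defined by a homomorphism $\Lambda\to K$.
\end{cor}

For example, let $n\ge3$. Taking $G=\SL(3,\R)\subset H=\SL(n,\R)$ and
$\Lambda=\SL(n,\Z)$, we find that every such cocycle is cohomologous to one
with finite range. Taking $G=\SL(n,\R)$ and $H=G\ltimes\R^n$, and inducing,
we find that every cocycle from the action of $\SL(n,\Z)$ on~$\T^n$ to~$K$
comes from a homomorphism $\SL(n,\Z)\ltimes\Z^n\to K$.

\begin{cor}\label{finite}
In Thm.~\ref{main}, suppose $H$ is semisimple with no compact factors. Then
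only finitely many connected groups~$K$, up to isomorphism, occur over a
given~$M$.
\end{cor}

The closest earlier result on measurable cocycles that we know is due to Popa
and Vaes \cite{PV}. They classified the cocycles of $\SL(n,\Z)$ on~$\T^n$ for
$n\ge5$, with a larger class of target groups. Their method needs
property~(T) for stabilizers of vectors. Such stabilizers are often amenable
in our setting, and we do not use them. The work of Furman \cite{Fu}, Ioana
\cite{Io}, and Drimbe and Vaes \cite{DV} on translation actions with
countable targets corresponds to the case where $G$ is a direct factor
of~$H$. Other classifications assume regularity: see \cite{DK,VW} for
H\"older cocycles over abelian actions, \cite{DSVX} for smooth partially
hyperbolic actions, and \cite{RHW} for real-analytic actions of lattices.

Our main new step is Prop.~\ref{improve}, which extracts a form of H\"older
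regularity from a cocycle that is only measurable. Its proof applies
property~(T) to a rescaled limit, as Fisher and Margulis \cite{FM} did for
almost isometric actions. For rank-one factors it uses Popa's spectral gap
argument \cite{Po} instead. This regularity is enough to construct stable
holonomies. We assemble them into a group by using ergodic singular elements
of a split torus, an idea from the theory of higher-rank abelian actions that
also appears in \cite{RHW}.

Theorem~\ref{main} is false for $\SO(n,1)$ and $\SU(n,1)$
(Example~\ref{rankone}). We do not know whether it holds for
$\operatorname{Sp}(n,1)$ and $F_4^{-20}$, or whether its smoothness assertion
holds for noncompact~$M$.

\section{The measurable category}

In this section we prove Thm.~\ref{extend}, and we assume its hypotheses. We
may take $G$ to be simply connected, so that it is the direct product of its
simple factors.

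Write $(\pi(h)f)(x)=f(xh)$ and $\alpha_g=\alpha(\cdot,g)$. The map
$g\mapsto\alpha_g$ is continuous in measure. We use $|\cdot|$ for pointwise
norms (Hilbert--Schmidt norms, for operators) and $\|\cdot\|$ for $L^2$
norms. We often use the fact that a connected noncompact simple Lie group has
no nontrivial finite-dimensional unitary representation.

\subsection{Spectral gap and local rigidity}

The two lemmas of this subsection are variants of known ones; compare
\cite[Lem.~3.1]{KM} and \cite{Po,Fu,Io,DV}.

\begin{lem}\label{twist}
Suppose a connected Lie group~$S$ has a spectral gap on~$X$, and
$\gamma\colon X\times S\to U(N)$ is a Borel cocycle. Then the representation
$\gamma_g\pi(g)$ on $L^2(X,\mathbb C^N)$ has at most $N$ independent fixed
vectors, and has no almost invariant vectors orthogonal to them.
\end{lem}

\begin{proof}
Pointwise inner products of fixed vectors are constant, which gives the first
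assertion. Let $v_j$ be almost invariant unit vectors orthogonal to the fixed
vectors. Then $v_j\to0$ weakly. The functions $|v_j|$ are almost invariant,
so they tend to~$1$ in~$L^2$, and we may assume $|v_j|=1$. Choose $N+1$ large
indices such that the corresponding vectors are nearly orthogonal. Their
pointwise inner products are nearly invariant, hence close to their
integrals. At some point we obtain $N+1$ nearly orthonormal vectors
in~$\mathbb C^N$, which is impossible.
\end{proof}

Simple groups of real rank at least two have property~(T)
\cite[\S3.5]{BHV}, so $G$ has a spectral gap on~$X$.

Embed $K$ in a product $\prod U(n_r)$ by irreducible representations. We call
the resulting cocycles into $U(n_r)$ the \emph{blocks} of~$\alpha$. For one
block, again denoted $\alpha\colon X\times G\to U(n)$, let $G$ act on
$L^2(X,M_n(\mathbb C))$ by
\[ g\cdot B=\alpha_g\,(\pi(g)B)\,\alpha_g^{-1}. \]
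If $B$ is fixed, then $kB(x)k^{-1}$ is an invariant function on the ergodic
space $X\times_\alpha K$. So $B$ is a constant scalar, by Schur's Lemma. If
$G_i$ has rank one, then the $G^i$-fixed vectors form a finite-dimensional
representation of~$G_i$, so they are also scalars.

Fix a compact symmetric neighborhood $\Omega$ of the identity in~$G$. By
Lem.~\ref{twist}, there is a constant~$c_0$ such that
\begin{equation}\label{gap}
\dist(B,\mathbb CI)\le c_0\sup_{g\in\Omega\cap S}\|g\cdot B-B\|,
\end{equation}
whenever $S=G$, or $S=G^i$ with $G_i$ of rank one.

Let $\cG$ be the group of measurable maps $X\to K$, with the $L^2$ metric.

\begin{lem}\label{local}
Let $\alpha^j\colon X\times G\to K$ be Borel cocycles with
$\alpha^j_g\to\alpha_g$ uniformly on~$\Omega$. For large~$j$ there are
$w_j\in\cG$ with $w_j\to1$ and $\alpha_g\,\pi(g)w_j=w_j\,\alpha^j_g$ for all
$g\in G$.
\end{lem}

\begin{proof}
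In each block, define a unitary representation by
$\rho_j(g)w=\alpha_g(\pi(g)w)(\alpha_g^j)^{-1}$. Then
$\delta_j=\sup_{g\in\Omega}\|\rho_j(g)I-I\|\to0$. We claim that, for each
simple factor~$G_i$, the distance from~$I$ to the $\rho_j(G_i)$-fixed vectors
tends to zero. If $G_i$ has higher rank, this follows from property~(T).

Suppose $G_i$ has rank one. Let $g\in G_i$ and $w=\rho_j(g)I$. For
$g'\in\Omega\cap G^i$, we have $\|\rho_j(g')w-w\|\le\delta_j$ and
$g'\cdot w=(\rho_j(g')w)(\rho_j(g')I)^*$. Hence
$\|g'\cdot w-w\|\le2\delta_j$. By~\eqref{gap},
$|\langle\rho_j(g)I,I\rangle|\to n=\|I\|^2$, uniformly in $g\in G_i$. The
complement of the $G_i$-fixed vectors has no finite-dimensional
subrepresentation, so it is weakly mixing. The claim follows.

Thus the diameter of $\rho_j(G)I$ tends to zero, and there are $G$-fixed
vectors $v_j\to I$. Combine the blocks. The distance from $v_j(x)$ to~$K$ is
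$G$-invariant, so it is a constant, which tends to zero. For large~$j$, let
$w_j(x)$ be the point of~$K$ nearest to $v_j(x)$.
\end{proof}

\subsection{Regularity of a measurable cocycle}

Fix an inner product on~$\fh$ and an orthonormal basis $Y_1,\dots,Y_d$. For
$L^2$ functions on~$X$ with values in a separable Hilbert space, let
$\Delta\ge0$ be the self-adjoint operator with quadratic form
$\|\nabla f\|^2=\sum\|d\pi(Y_i)f\|^2$. The semigroup $e^{-t\Delta}$ is given
by averaging against the heat kernel of~$H$ \cite[\S8]{Ne}. Hence
\[ R_t=(1+t\Delta)^{-1}=\int_H\pi(h)\,d\nu_t(h) \]
for a probability measure~$\nu_t$. Define
\[ \cE_t(f)=\langle f-R_tf,f\rangle
=\tfrac12\int\|\pi(h)f-f\|^2d\nu_t(h)
=\min_{f'}\bigl(\|f-f'\|^2+t\|\nabla f'\|^2\bigr). \]
The minimum is attained at $f'=R_tf$. This measures the oscillation of~$f$ at
scale $\sqrt t$. The function $\cE_t^{1/2}$ is a seminorm, with the following
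properties.
\begin{enumerate}
\item[(E1)] $\cE_t(f)$ decreases to~$0$ as $t\downarrow0$. Also
$\|f-R_tf\|^2\le\cE_t(f)\le\|f\|^2$ and
$\cE_{t'}(R_tf)\le(t'/t)\,\cE_t(f)$.
\item[(E2)] $\|\pi(\exp Y)f-f\|\le3\,\cE_t(f)^{1/2}$ if $|Y|^2\le t$.
\item[(E3)] $\cE_t(f_1f_2)^{1/2}\le\cE_t(f_1)^{1/2}+\cE_t(f_2)^{1/2}$ if the
values of $f_1,f_2$ are operators of operator norm at most~$1$.
\item[(E4)] $\cE_t(f)-\|f-R_tf\|^2\le2\bigl(\cE_{2t}(f)-\cE_t(f)\bigr)$.
\item[(E5)] If $\|\Ad g^{\pm1}\|^2\le L$, then
$\cE_{t/L}(f)\le\cE_t(\pi(g)f)\le\cE_{Lt}(f)$, and
\[ \|R_t\pi(g)f-\pi(g)R_tf\|^2\le4\bigl(\cE_{Lt}(f)-\cE_{t/L}(f)\bigr). \]
\end{enumerate}
Properties (E1)--(E4) follow from the three formulas for~$\cE_t$ and the
spectral theorem. The first part of (E5) follows from
$\|\nabla\pi(g^{\pm1})f\|^2\le L\|\nabla f\|^2$. It shows that
$\pi(g)^{-1}R_t\pi(g)$, like $R_t$, lies between $R_{Lt}$ and $R_{t/L}$. The
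second part follows, because $0\le T\le T'\le1$ implies
$\|Tf\|^2\le\langle T'f,f\rangle$.

Now fix a block $\alpha\colon X\times G\to U(n)$.

\begin{defn}
A \emph{frame} is a measurable family of operators
$\xi(x)\colon W\to\mathbb C^n$ with $\xi\xi^*=I$. The separable Hilbert
space~$W$ may depend on the frame. For frames $\xi,\zeta$, put
\begin{align*}
g\xi&=\alpha_g\,\pi(g)\xi, & k_\xi(x,h)&=\xi(x)\,\xi(xh)^*,\\
D_t(\xi,\zeta)&=\cE_t(\xi^*\zeta)^{1/2}, &
e_t(\xi)&=\sup_{g\in\Omega}D_t(\xi,g\xi).
\end{align*}
\end{defn}

One may regard the kernel $k_\xi$ as an approximate parallel transport. The
quantity $D_t(\xi,\xi)$ need not vanish, but $D_t$ is symmetric, and
satisfies the triangle inequality by~(E3). Since
$(g\xi)^*(g\zeta)=\pi(g)(\xi^*\zeta)$, (E5) gives
\begin{equation}\label{move}
D_{t/L}(\xi,\zeta)\le D_t(g\xi,g\zeta)\le D_{Lt}(\xi,\zeta).
\end{equation}
Let $\|\cdot\|_t$ be the norm of $L^2(X\times H)$, with the measure~$\nu_t$
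on~$H$, and write $k_\xi(h)=k_\xi(\cdot,h)$. For $F=\xi^*\zeta$, expanding
the square gives
\[ \|\pi(h)F-F\|^2=2n-2\operatorname{Re}\langle k_\xi(h),k_\zeta(h)\rangle
\ge\|k_\xi(h)-k_\zeta(h)\|^2. \]
Therefore
\begin{gather}
D_t(\xi,\zeta)^2=n-\operatorname{Re}\langle k_\xi,k_\zeta\rangle_t,\qquad
\|k_\xi-k_\zeta\|_t\le\sqrt2\,D_t(\xi,\zeta),\label{kernel}\\
\|k_\xi(\exp Y)-k_\zeta(\exp Y)\|\le3D_t(\xi,\zeta)
\quad\text{if }|Y|^2\le t.\label{pointwise}
\end{gather}

We also need the matrix-valued function
\[ B_t(\xi,\zeta)=\xi\,(F-R_tF)\,\zeta^*
=I-\int k_\xi(h)\,k_\zeta(h)^*\,d\nu_t(h). \]
The integral of its trace is $D_t(\xi,\zeta)^2$. Comparing $B_t(g\xi,g\zeta)$
with $g\cdot B_t(\xi,\zeta)$ by the first formula, and with $B_t(\xi,\zeta)$
by the second, we obtain
\begin{equation}\label{Binv}
\|g\cdot B_t(\xi,\zeta)-B_t(\xi,\zeta)\|
\le\|R_t\pi(g)F-\pi(g)R_tF\|+\|k_{g\xi}-k_\xi\|_t+\|k_{g\zeta}-k_\zeta\|_t.
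\end{equation}
Finally, $p=\zeta^*\zeta$ is a field of projections of rank~$n$. Put
\[ \kappa_\zeta(x)=\tr B_t(\zeta,\zeta)(x)
=\int\bigl|p(xh)(1-p(x))\bigr|^2\,d\nu_t(h). \]
Since $F=Fp$, the Cauchy--Schwarz inequality gives, for every frame~$\xi$,
\begin{equation}\label{normal}
\bigl|R_t(\xi^*\zeta)\,(1-p)\bigr|^2\le\kappa_\zeta\quad\text{pointwise.}
\end{equation}

\begin{prop}\label{improve}
There is an integer $m\ge2$ with the following property. If $\xi$ is a frame,
$t>0$, $0<\epsilon\le1/m$, and $e_t(\xi)\le\epsilon$, then some frame~$\xi'$
satisfies
\[ e_{t/m}(\xi')\le\epsilon/2\quad\text{and}\quad
D_{t/m}(\xi,\xi')\le m\epsilon. \]
\end{prop}

\begin{proof}
Otherwise, for each $j\ge2$ there is a counterexample
$(\xi_j,t_j,\epsilon_j)$ with $m=j$. We omit the index~$j$ from frames. Fix a
nonprincipal ultrafilter~$\omega$. For nonnegative quantities $u_j(t)$, put
\[ [u]=\limsup_{s\to0}\ \lim_{j\to\omega}\ u_j(st_j)/\epsilon_j. \]

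\step{1}{Properties of the limit.}
For a probability density $f\in C_c(G)$, let $\xi^f$ be the frame on
$L^2(G,W)$ defined by $\xi^f(x)w=\int f(g)^{1/2}(g\xi)(x)w(g)\,dg$. Its
kernel is
\[ k^f=\int f(g)\,k_{g\xi}\,dg, \]
and the kernel of $g\xi^f$ is $k^{gf}$, where $gf$ is the left translate. We
call the frames $g\xi^f$ \emph{averages}.

A compact set $\Omega'\subset G$ lies in a power of~$\Omega$. So \eqref{move}
and the triangle inequality give $c=c(\Omega')$ with
\begin{equation}\label{tame}
D_t(g\xi,g'\xi)\le c\,\epsilon_j\quad\text{for $g,g'\in\Omega'$ and
$t\le t_j/c$.}
\end{equation}
By \eqref{kernel}, the same bound holds for averages over~$\Omega'$.

Let $\zeta,\zeta'$ be averages, and $F=\zeta^*\zeta'$. Then
$\lim_\omega D_{st_j}(\zeta,\zeta')/\epsilon_j$ is finite for small~$s$, and
monotone in~$s$, so it converges as $s\to0$. Hence
$[(\cE_{Lt}(F)-\cE_{t/L}(F))^{1/2}]=0$ for every $L\ge1$. From \eqref{move}
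and (E4), we get
\begin{equation}\label{stable}
[D_t(g\zeta,g\zeta')]=[D_t(\zeta,\zeta')]=[\,\|F-R_tF\|\,].
\end{equation}
Also $[D_t(\zeta,\zeta')^2]=0$, because $\epsilon_j\to0$; so the scalar
component of $B_t(\zeta,\zeta')$ is negligible. Thus \eqref{gap},
\eqref{Binv}, and (E5) give, for $S$ as in~\eqref{gap},
\begin{equation}\label{key}
[\,\|B_t(\zeta,\zeta')\|\,]\le c_0\Bigl[\sup_{g\in\Omega\cap S}
\bigl(\|k_{g\zeta}-k_\zeta\|_t+\|k_{g\zeta'}-k_{\zeta'}\|_t\bigr)\Bigr].
\end{equation}

\step{2}{For every $\eta>0$, there is an average $\zeta$ with
$[\delta_t]\le\eta$, where
$\delta_t=\sup_{g\in\Omega}\|k_{g\zeta}-k_\zeta\|_t$.}
For real $f\in C_c(G)$ with integral zero, define $k^f$ by the same formula,
and put $N(f)=[\,\|k^f\|_t\,]$. By \eqref{kernel}, inner products of such
kernels are linear combinations of terms $D_t(\zeta,\zeta')^2$ with
$\zeta,\zeta'$ averages. Step~1 therefore shows that $N$ is a $G$-invariant
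Hilbert seminorm. By \eqref{tame},
\begin{equation}\label{equi}
\|k^f\|_t\le\sqrt2\,c\,\epsilon_j\|f\|_{L^1}
\quad\text{if $f$ is supported in~$\Omega'$ and $t\le t_j/c$.}
\end{equation}
So $G$ acts continuously, by affine isometries, on the Hausdorff completion
of $\{f:\int f=1\}$.

Fix a probability density~$f_0$. We claim that its orbit under each simple
factor~$G_i$ is bounded. In higher rank this is Delorme's Theorem
\cite[Thm.~2.12.4]{BHV}.

Let $G_i$ have rank one. Put $\zeta=\xi^{f_0}$, $\zeta'=g\zeta$ with
$g\in G_i$, and $F=\zeta^*\zeta'$. Since $g$ commutes with~$G^i$,
\eqref{move}, \eqref{kernel}, and \eqref{tame} bound the right side of
\eqref{key}, for $S=G^i$, independently of~$g$. Put $u=F-R_tF$,
$p=\zeta^*\zeta$, and $p'=\zeta'^*\zeta'$. Then
$u=pup'+(1-p)u+pu(1-p')$. We have $\|pup'\|=\|B_t(\zeta,\zeta')\|$, and
$(1-p)F=F(1-p')=0$. So \eqref{normal} and its adjoint give
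\[ \|u\|\le\|B_t(\zeta,\zeta')\|+D_t(\zeta,\zeta)+D_t(\zeta',\zeta'). \]
By \eqref{stable}, $[D_t(\zeta,g\zeta)]$ is bounded independently of~$g$.
Hence so is $N(gf_0-f_0)$, and the claim follows.

Thus $Gf_0$ is bounded. Its circumcenter is fixed, and lies in its closed
convex hull. So some probability density $f\in C_c(G)$ has $N(gf-f)\le\eta$
for all~$g$. Let $\zeta=\xi^f$. By \eqref{equi}, the supremum over~$\Omega$
can be approximated on a finite set, so $[\delta_t]\le\eta$.

\step{3}{Construction of $\xi'$.}
Let $\zeta$ be as in Step~2. Write $p=\zeta^*\zeta$, $\bar p=R_tp$,
$B=B_t(\zeta,\zeta)$, and $\kappa=\kappa_\zeta$. From \eqref{key} with $S=G$,
and the second formula for~$B_t$, we have
\begin{equation}\label{kappa}
[\,\|\kappa\|\,]\le2\sqrt n\,c_0\eta,\qquad
\|\kappa_{g\zeta}-\kappa\|\le2\sqrt n\,\delta_t\quad(g\in\Omega).
\end{equation}
Let $\theta=\zeta\bar p$. Then $B\ge0$ and
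$I\ge\theta\theta^*\ge\theta\zeta^*\zeta\theta^*=(I-B)^2$. Define a frame by
$\xi'=(\theta\theta^*)^{-1/2}\theta$ where $\kappa<1/2$, and $\xi'=\zeta$
elsewhere. Where $\kappa<1/2$, the singular values of~$\theta$ lie in
$[1-\kappa,1]$. So, everywhere,
\begin{equation}\label{round}
|\xi'-\theta|\le4\sqrt n\,\kappa.
\end{equation}

Let $g\in\Omega$, and put $F=\zeta^*(g\zeta)$, $\bar F=R_tF$, and
$p_g=\pi(g)p=(g\zeta)^*(g\zeta)$. We compare $\xi'^*(g\xi')$ with the slowly
varying function $\bar F\,\pi(g)\bar p$, using three estimates.
\begin{itemize}
\item By \eqref{round}, $\xi'^*(g\xi')$ is within $8\sqrt n\,\|\kappa\|$ of
$\bar p\,F\,\pi(g)\bar p$.
\item We have $\|\bar pF-\bar Fp_g\|\le\delta_t$, because
\[ (\bar pF-\bar Fp_g)(x)=\int\zeta(xh)^*\,
\bigl(k_\zeta-k_{g\zeta}\bigr)(x,h)^*\,(g\zeta)(x)\,d\nu_t(h). \]
\item We have
\[ \bar F\,\pi(g)\bar p-\bar Fp_g\,\pi(g)\bar p
=\bar F(1-p_g)\cdot\pi(g)\bigl((1-p)\bar p\bigr). \]
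By \eqref{normal}, this is pointwise at most
$(\kappa_{g\zeta}\cdot\pi(g)\kappa)^{1/2}
\le\frac12(\kappa_{g\zeta}+\pi(g)\kappa)$.
\end{itemize}
Together with \eqref{kappa}, these give a constant $c_1$, depending only on
$n$ and~$c_0$, such that
\begin{equation}\label{close}
\Bigl[\sup_{g\in\Omega}\|\xi'^*(g\xi')-\bar F\,\pi(g)\bar p\|\Bigr]<c_1\eta.
\end{equation}

\step{4}{Completion of the proof.}
Take $\eta=1/(4c_1)$. Fix a small $s$, and construct $\xi'$ with $t=st_j$.
Put $t'=t_j/j$. The following estimates hold for $\omega$-almost all~$j$,
uniformly in $g\in\Omega$, with implied constants independent of~$j$.

By \eqref{tame}, $\cE_t(F)$ and $\cE_t(p)$ are $O(\epsilon_j^2)$. So (E1),
(E3), and (E5) give
$\cE_{t'}(\bar F\,\pi(g)\bar p)^{1/2}=O(\epsilon_j/\sqrt j)$. By
\eqref{close},
\[ e_{t'}(\xi')\le\epsilon_j/4+O(\epsilon_j/\sqrt j)\le\epsilon_j/2. \]
Also
$\|\xi'-\zeta\|\le4\sqrt n\,\|\kappa\|+\|p-\bar p\|=O(\epsilon_j)$, so
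\[ D_{t'}(\xi,\xi')\le D_{t'}(\xi,\zeta)+\|\xi'-\zeta\|
=O(\epsilon_j)\le j\epsilon_j. \]
This contradicts the choice of the counterexamples.
\end{proof}

\subsection{Lifting contracted elements}

Let $\cA=\cG\rtimes H$, with product
$(w,h)(w',h')=(w\,\pi(h)w',hh')$. This is a Polish group. The map
$g\mapsto\tilde g=(\alpha_g,g)$ is a continuous homomorphism $G\to\cA$.

Let $A$ be a maximal connected $\R$-split torus in~$G$, and let
$\fh=\bigoplus\fh_\lambda$ be its weight decomposition. For $a\in A$, write
$\lambda(a)$ for $\lambda(\log a)$, and put
\[ \fu_a=\bigoplus_{\lambda(a)<0}\fh_\lambda,\qquad
\fl_a=\bigoplus_{\lambda(a)=0}\fh_\lambda. \]
Let $U_a=\exp\fu_a$ and $L_a$ be the corresponding connected Lie subgroups.

\begin{prop}\label{hol}
For each $a\in A$, there is a continuous map $Y\mapsto w_Y$ from $\fu_a$
to~$\cG$, such that $\tilde a^l(w_Y,\exp Y)\tilde a^{-l}\to1$ as
$l\to+\infty$.
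\end{prop}

\begin{proof}
Enlarge $\Omega$ so that it contains~$a$, and work first in one block. The
constant frame~$I$ satisfies
$e_t(I)=\sup_{g\in\Omega}\cE_t(\alpha_g)^{1/2}\to0$ as $t\to0$, since
$\{\alpha_g\}_{g\in\Omega}$ is compact in~$L^2$. Iterating
Prop.~\ref{improve}, we obtain frames~$\xi_j$ and scales $t_j=t_0m^{-j}$ with
\begin{equation}\label{holder}
e_{t_j}(\xi_j)\le2^{-j},\qquad D_{t_{j+1}}(\xi_j,\xi_{j+1})\le2^{-j}.
\end{equation}

Conjugation by~$\tilde g$ makes sense on pairs $(w,h)$ with $w$ any
matrix-valued $L^2$ function. It preserves the $L^2$ distance between pairs
with the same second entry, and
\[ \tilde g\,(k_\xi(h),h)\,\tilde g^{-1}
=\bigl(k_{g\xi}(ghg^{-1}),\,ghg^{-1}\bigr). \]

Let $Y$ range over a bounded subset of~$\fu_a$. Put $Y_l=\Ad(a^l)Y$ and
$u_l=\exp Y_l$. Since $Y_l\to0$ exponentially, there is $0<\delta\le1$ such
that $j(l)=\lfloor\delta l\rfloor$ satisfies $|Y_l|^2\le t_{j(l)+1}$ for
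large~$l$. Define
\[ W_l=\tilde a^{-l}\,\bigl(k_{\xi_{j(l)}}(u_l),u_l\bigr)\,\tilde a^l. \]
All $W_l$ have second entry $\exp Y$. By \eqref{pointwise} and
\eqref{holder}, the distance from $W_{l+1}$ to $W_l$ is
\[ \|k_{a^{-1}\xi_{j(l+1)}}(u_l)-k_{\xi_{j(l)}}(u_l)\|\le6\cdot2^{-j(l)}. \]
This is summable, so $W_l$ converges uniformly to some $(w_Y,\exp Y)$.

For $i\le j(l)$, the same estimates give
\[ \|k_{\xi_{j(l)}}(u_l)-I\|\le6\cdot2^{-i}+\|k_{\xi_i}(u_l)-I\|. \]
For fixed~$i$ the last term tends to zero, so the left side tends to zero
uniformly. Therefore
\[ (w_Y,\exp Y)=\lim_{l\to\infty}\tilde a^{-l}(I,u_l)\,\tilde a^l, \]
uniformly in~$Y$. This formula involves no frames. Applied in all blocks, it
shows that $w_Y$ takes values in~$K$ and is continuous in~$Y$. It also shows
that the distance from $\tilde a^l(w_Y,\exp Y)\tilde a^{-l}$ to $(I,u_l)$
tends to zero.
\end{proof}

\subsection{The extension theorem}

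\begin{proof}[Proof of Thm.~\ref{extend}]
The constants in~$Z$ form a compact central subgroup of~$\cA$. Let
$\cB=\cA/Z$, with projection $q\colon\cB\to H$. We also write $\tilde g$ for
its image in~$\cB$. We will construct a continuous homomorphism
$\sigma\colon H\to\cB$ that splits~$q$ and extends $g\mapsto\tilde g$.

Let $A'$ be the set of $a\in A$ such that the simple factors in which $a$ has
trivial component have total rank at most one. Its complement is a finite
union of subspaces of codimension at least two. So $A'$ is open, connected,
and symmetric, and it meets every hyperplane.

\step{1}{For $a\in A$, the map $q$ is injective on the group of elements
contracted by~$\tilde a$. For $a\in A'$, it is injective on the centralizer
$\cB_a$ of~$\tilde a$.}
Conjugation by~$\tilde a$ preserves the distance from $w\in\cG$ to~$Z$. This
gives the first assertion.

Suppose $w\in\cG$ commutes with $\tilde a$ modulo~$Z$. Each block of~$w$ is
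then an eigenvector for $B\mapsto a\cdot B$. By Mautner's Lemma, it is fixed
by the elements of~$G$ that are contracted by $a$ or~$a^{-1}$. These generate
every simple factor in which $a$ is nontrivial. For $a\in A'$, \eqref{gap}
shows that each block of~$w$ is scalar. So $w\in Z$.

\medskip
By Prop.~\ref{hol}, we now have continuous homomorphisms
$s_a\colon U_a\to\cB$, where $s_a(u)$ is the unique lift of~$u$ contracted
by~$\tilde a$. Uniqueness has three consequences.
\begin{enumerate}
\item[(a)] If $b\in\cB_a$, then $b\,s_a(u)\,b^{-1}=s_a(q(b)\,u\,q(b)^{-1})$.
\item[(b)] Let $a'\in A$. If $Y\in\fu_a\cap\fu_{a'}$, then
$s_a(\exp Y)=s_{a'}(\exp Y)$. If $Y\in\fu_a\cap\fl_{a'}$, then
$s_a(\exp Y)\in\cB_{a'}$. (Apply (a) to the powers of~$\tilde a'$.)
\item[(c)] If $a\in A'$, $b\in\cB_a$, and $q(b)$ commutes with $a'\in A$,
then $b\in\cB_{a'}$. (The commutator of $b$ and~$\tilde a'$ lies in
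$\cB_a\cap\ker q$.)
\end{enumerate}

\step{2}{For $a\in A'$, there is a continuous homomorphism
$s^0_a\colon L_a\to\cB_a$ that splits~$q$.}
Let $\fm_a$ be the set of $Y\in\fl_a$ such that $\exp(tY)$ lifts to a
continuous one-parameter subgroup of~$\cB_a$. It is invariant under
$\Ad\exp(tY)$ for $Y\in\fm_a$, so its span is a subalgebra. Use canonical
coordinates of the second kind, for a basis chosen from~$\fm_a$. They show
that the corresponding connected Lie subgroup lies in $q(\cB_a)$, and that
the inverse of $q|_{\cB_a}$ is continuous on it. So $\fm_a$ is a subalgebra,
and we need only show $\fm_a=\fl_a$.

By (b), $\fm_a$ contains $\fh_\lambda$ whenever $\lambda\ne0$ and
$\lambda(a)=0$. For any $\lambda\ne0$, choose $a'\in A'$ with
$\lambda(a')=0$. Then, by (c),
\[ [\fh_\lambda,\fh_{-\lambda}]\subset\fm_{a'}\cap\fh_0\subset\fm_a. \]
Next, let $z\in H$ centralize~$G$. Lemma~\ref{local}, applied to the cocycles
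$\pi(z)\alpha_g$ as $z\to1$, gives lifts of~$z$ that centralize~$\tilde G$
and tend to~$1$. They are unique in~$\cB$, so they form a continuous local
homomorphism. Hence $\fm_a$ contains the centralizer $\fh^G$.

Finally,
\begin{equation}\label{h0}
\fh_0=\fh^G+\sum_{\lambda\ne0}[\fh_\lambda,\fh_{-\lambda}].
\end{equation}
Indeed, suppose a functional on~$\fh_0$ vanishes on the right side, and
extend it by zero on the other weight spaces. It is killed by every root
space of~$\mathfrak g$, so it is $G$-invariant. As it vanishes on~$\fh^G$, it
is zero by complete reducibility. Thus $\fm_a=\fl_a$.

\step{3}{For $a\in A'$, define a germ at the identity of~$H$ by
\[ \sigma_a(vzu)=s_{a^{-1}}(v)\,s^0_a(z)\,s_a(u)
\qquad(v\in U_{a^{-1}},\ z\in L_a,\ u\in U_a\text{ small}). \]
This germ does not depend on~$a$.}
If $a'$ is close to~$a$, then $\fl_{a'}\subset\fl_a$, and
\[ \fu_{a'}=(\fu_{a'}\cap\fl_a)\oplus\fu_a,\qquad
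\fu_{a'^{-1}}=\fu_{a^{-1}}\oplus(\fu_{a'^{-1}}\cap\fl_a). \]
So a small $h$ can be written $h=(vv')\,z'\,(u'u)$, with
$v\in U_{a^{-1}}$, $v'\in U_{a'^{-1}}\cap L_a$, $z'\in L_{a'}$,
$u'\in U_{a'}\cap L_a$, and $u\in U_a$. By (b) and (c),
\[ \sigma_{a'}(h)=s_{a^{-1}}(v)\,s_a^0(v'z'u')\,s_a(u)=\sigma_a(h). \]
Since $A'$ is connected, all the germs agree. Call the common germ~$\sigma$.

\step{4}{Completion of the proof.}
Fix $a\in A'$. For small $h,h'$, we have $\sigma(hh')=\sigma(h)\sigma(h')$ in
each of three cases: for $h'\in U_a$, by the definition of~$\sigma_a$; for
$h'\in L_a$, by~(a); and for $h'\in U_{a^{-1}}$, because
$\sigma=\sigma_{a^{-1}}$. So $\sigma$ is a local homomorphism, and extends to
the universal cover of~$H$.

It agrees with $g\mapsto\tilde g$ on the root groups of~$G$, by Step~1, hence
on~$G$. The central subgroup $\pi_1(H)$ therefore maps into
$\cB_a\cap\ker q=\{1\}$. So $\sigma$ is defined on~$H$.

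Let $\hat H$ be the preimage of $\sigma(H)$ in~$\cA$. It is a central
extension of $H$ by~$Z$, hence a Lie group, and it contains~$\tilde G$. Its
first coordinate is the required cocycle~$\beta$.
\end{proof}

\section{The geometric category}

\subsection{Spectral gap on homogeneous spaces}

For homogeneous spaces, the spectral gap hypothesis of Thm.~\ref{extend}
follows from irreducibility. The following result is known when $H$ is
semisimple with finite center and no compact factors (see the introduction of
\cite{KeS}).

\begin{prop}\label{homgap}
Let $X=\Lambda\bs H$, with $\Lambda$ a lattice. Suppose $G_1,G_2$ are
connected noncompact simple Lie groups with commuting images in~$H$, and each
is ergodic on~$X$. Then $G_1$ has a spectral gap on~$X$.
\end{prop}

\begin{proof}
We may assume $H$, $G_1$, and $G_2$ are simply connected, and we induct on
$\dim H$. We use the Borel Density Theorem in the following form
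\cite[\S3.2]{Z84}: a $G_1$-invariant probability measure on the projective
space of a representation is supported on fixed points.

It implies that a subalgebra $\mathfrak j$ normalized by~$\Lambda$ is an
ideal. Indeed, the equivariant map $\Lambda h\mapsto\Ad(h^{-1})\mathfrak j$
must be $G_1$-invariant, hence constant.

\step{1}{The case where the radical~$R$ is nontrivial.}
The group $(\overline{\Lambda R})^\circ$ is solvable \cite[Thm.~8.24]{Ra} and
normal, so it is~$R$. Hence $\Lambda\cap R$ is a lattice in~$R$. Let $V$ be
the center of the nilradical of~$R$. It is a nontrivial vector group, normal
in~$H$, and $\Lambda\cap V$ is a lattice in it
\cite[Thm.~3.3 and Prop.~2.17]{Ra}. By induction, $G_1$ has a spectral gap on
$X/V$.

Let $\Xi\subset\hat V$ be the lattice of characters trivial on
$\Lambda\cap V$. For $H$-fixed $\chi\in\Xi$, let $\cH_\chi\subset L^2(X)$ be
the $\chi$-eigenspace of~$V$. Let $\cH'$ be the orthogonal complement of
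these spaces. All are $H$-invariant, and $\cH_1=L^2(X/V)$.

Expand in Fourier series along the $V$-orbits. This shows that the spectral
measure class of~$V$ on~$\cH'$ comes from Haar measure on~$H$ under the maps
$h\mapsto\chi\circ\Ad h$, for $\chi\in\Xi$ not fixed by~$H$.

Suppose $\chi\circ\Ad h$ is $G_1$-fixed for a set of~$h$ of positive measure.
By analyticity this holds for all~$h$, so the normal closure $J$ of~$G_1$
fixes~$\chi$. Since $J\Lambda$ is dense, the connected $H$-orbit of~$\chi$
lies in~$\Xi$, and $\chi$ is fixed.

So the spectral measures on $\cH'$ give no mass to $\hat V^{G_1}$. Almost
invariant vectors in~$\cH'$ would then yield, in the limit, an invariant
probability measure on the projective space of $\hat V/\hat V^{G_1}$. This is
impossible, as there are no fixed points.

It remains to exclude almost $G_1$-invariant unit vectors
$f_j\in\cH_{\chi_j}$ with $\chi_j\ne1$. The functions $|f_j|$ live on $X/V$,
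so we may assume $|f_j|=1$. For $g\in G_2$, the function
$\pi(g)f_j\cdot\overline{f_j}$ lives on $X/V$, has modulus one, and is almost
$G_1$-invariant, uniformly in~$g$. So, for large~$j$, we have
$|\langle\pi(g)f_j,f_j\rangle|\ge1/2$ for all $g\in G_2$. This contradicts
the weak mixing of~$G_2$ on~$X$.

\step{2}{The case where $H$ is semisimple.}
The group $(\overline{\Lambda Z(H)})^\circ$ is normal. It is also abelian,
since its commutators lie in~$\Lambda$, so it is trivial. Thus $X$ is a
finite cover of a homogeneous space of the adjoint group. By
Lem.~\ref{twist}, spectral gap passes to ergodic finite covers. So we may
assume $H=H_0\times C_0$ is adjoint, where $C_0$ is compact and $H_0$ has no
compact factors.

By ergodicity, $\Lambda$ projects densely to~$C_0$, and hence injectively to
a lattice in~$H_0$. Up to finite index, this lattice is a product of
irreducible lattices $\Lambda_j\subset H_j$. Both $G_1$ and~$G_2$ map
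nontrivially to~$H_j$, so $\Rrank H_j\ge2$.

Apply the Margulis Arithmeticity and Superrigidity Theorems
\cite[Chs.~VIII and IX]{Ma}. They give simply connected, absolutely almost
simple groups $\mathbf H_j$ over number fields~$F_j$, and a continuous
surjection with compact kernel
\begin{equation}\label{arith}
H^*=\prod\mathbf H_j(F_j\otimes\R)\to H,
\end{equation}
which carries a finite-index subgroup of
$\Lambda^*=\prod\mathbf H_j(\mathcal O_{F_j})$ into~$\Lambda$. Lift $G_1$
to~$H^*$. By Lem.~\ref{twist}, it suffices to show that $G_1$ has a spectral
gap on $\Lambda^*\bs H^*$.

Clozel's Theorem \cite{Cl} implies that every noncompact simple factor of
$\mathbf H_j(F_j\otimes\R)$ has a spectral gap on
$\mathbf H_j(\mathcal O_{F_j})\bs\mathbf H_j(F_j\otimes\R)$. So
$L^2_0(\Lambda^*\bs H^*)$ is a finite sum of representations~$\tau$ with the
following property: some simple factor~$S$, into which $G_1$ maps
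nontrivially, has no almost invariant vectors in~$\tau$.

Some tensor power $\tau^{\otimes N}$ is then tempered on~$S$ (see \cite{Co}
and \cite[Ch.~5]{GN}). It is therefore weakly contained in
$L^2(S)\otimes\tau'$, where $\tau'$ is a representation of the other factors.
Since the image of $G_1$ in~$S$ is closed and nonamenable, $G_1$ has no
almost invariant vectors in $L^2(S)\otimes\tau'$. Hence it has none
in~$\tau$.
\end{proof}

Thus every higher-rank action on $\Lambda\bs H$ satisfies the hypotheses that
Thm.~\ref{extend} places on $G$ and~$X$.

\subsection{Smoothness of invariant sections}

\begin{lem}\label{smooth}
Suppose $X=\Lambda\bs H$ is compact, $G$ has a spectral gap on~$X$, and $G$
acts smoothly and unitarily on a Hermitian vector bundle over~$X$. Then every
invariant $L^2$ section~$\phi$ is smooth.
\end{lem}

\begin{proof}
Let $\rho$ be the representation of~$G$ on $L^2$ sections. Choose a smooth
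unitary connection. For $Y\in\fh$, let $\tau(t)$ be the unitary group given
by parallel transport along the flow of~$Y$. We show that
$\phi(t)=\tau(t)\phi$ is a smooth curve in~$L^2$ if $Y\in\fh^G$, or
$Y\in\fh_\lambda$ with $\lambda\ne0$.

Let $Y\in\fh_\lambda$, and choose $a\in A$ with $\Ad(a)Y=Y/2$. Then
$\rho(a)\tau(t)\rho(a)^{-1}=b(t)\tau(t/2)$, where $b(t)$ is a smooth family
of unitary bundle endomorphisms. So $\phi(t)=T(t)\phi(t/2)$, where
$T(t)=\rho(a)^{-1}b(t)$ is unitary and norm-smooth in~$t$. Hence
\[ \phi(t)=\lim_{l\to\infty}T(t)\,T(t/2)\cdots T(t/2^l)\,\phi. \]
By the Leibniz rule, each derivative of these products is bounded on compact
intervals, independently of~$l$. So $\phi(t)$ is smooth.

Let $Y\in\fh^G$. Put $T=\int f(g)\rho(g)\,dg$, where $f\in C_c(G)$ is a
symmetric probability density with $f(1)>0$. Then $\tau(t)T\tau(-t)$ is
norm-smooth in~$t$. By Lem.~\ref{twist}, $1$ is isolated in the spectrum
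of~$T$, and its spectral projection~$\Pi$ has finite rank. By Cauchy's
formula, $\tau(t)\Pi\tau(-t)$ is norm-smooth. Write $\phi=\Pi\psi$, with
$\psi$ a smooth section. Then $\phi(t)=\tau(t)\Pi\tau(-t)\cdot\tau(t)\psi$ is
smooth.

Thus, in local trivializations, $Y^r\phi$ is locally in~$L^2$ for all these
$Y$ and all~$r$. By \eqref{h0}, these vector fields generate~$\fh$, and their
brackets of length at most any given number span a distribution of constant
rank. Under exactly these conditions, the theorem of Katok and Spatzier
\cite[Thm.~2.1]{KS} says that $\phi$ is smooth.
\end{proof}

\subsection{Homogeneity of the bundle}

Recall that every ergodic component of a compact group extension of an
ergodic action is itself an extension by a closed subgroup
\cite[Cor.~3.8]{Z76}.

\begin{proof}[Proof of Thm.~\ref{main}]
Let $X=\Lambda\bs H$.

\step{1}{The case where $C$ is trivial.}
Write $P=X\times_\alpha K$, and let $\hat H$ and~$\beta$ be given by
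Thm.~\ref{extend}. As $\hat H$ is transitive on~$X$, we may take $\beta$ to
be strict \cite[App.~B]{Z84}. Then $\hat H\times K$ acts transitively on
$X\times_\beta K$, and the two copies of~$Z$ act in the same way.

Let $H'$ be the quotient of $\hat H\times K$ that identifies them. It
contains $K$ as a normal subgroup centralized by~$G$, and $H'/K=H$. The
group~$K$ is simply transitive on each fiber. So the stabilizer~$\Lambda'$ of
a point over the base coset maps isomorphically onto~$\Lambda$. It is
discrete, and it is a lattice because $P$ has an invariant probability
measure. Thus $P\cong\Lambda'\bs H'$.

\step{2}{The general case.}
The fiber product $X\times_MP$ is a $(C\times K)$-bundle over~$M$. Let $E$ be
an ergodic component, with structure group $D\subset C\times K$. Since $X$
and~$P$ are ergodic, $D$ projects onto both factors. So, with $N=D\cap K$, we
have
\[ E/N=X,\qquad E/(D\cap C)=P. \]
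By Step~1, $E=\Lambda'\bs H'$ with $H'/N=H$.

The preimage $K'$ of~$C$ is compact and normalized by~$G$, so it is
centralized by~$G$. It therefore acts by $G$-automorphisms of~$E$ over~$M$.
By ergodicity, every such automorphism is an element of~$D$. The resulting
homomorphism $K'\to D$ is the identity on~$N$ and on the quotient~$C$, so it
is an isomorphism. Let $C'$ correspond to $D\cap C$.

\step{3}{The smooth case.}
The bundle $P_0=\Lambda'\bs H'/C'$ is smooth. Choose a faithful unitary
representation of~$K$, and pull back to~$X$ the vector bundles associated to
$P_0$ and~$P$. The measurable isomorphism $P_0\to P$ is a bounded invariant
section of the bundle of homomorphisms between them. By Lem.~\ref{smooth}, it
is smooth.

As in \cite[\S1]{WZ}, an $\Ad(GK')$-invariant complement to the Lie algebra
of~$K'$ defines an invariant connection on $\Lambda'\bs H'\to M$. It induces
one on~$P_0$.
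\end{proof}

\begin{rem}\label{nonergodic}
If $P$ is not ergodic, apply the theorem to an ergodic component~$P_1$, with
structure group~$K_1$. Then $P\cong P_1\times_{K_1}K$, and Step~3 applies to
this isomorphism. So every smooth equivariant principal $K$-bundle over a
compact~$M$ as in the theorem has an invariant connection, and its ergodic
components are smooth, standard subbundles.
\end{rem}

\begin{proof}[Proof of Cor.~\ref{super}]
After reducing~$K$, we may assume the skew product is ergodic. The Lie
algebra extension defined by~$\hat H$ splits, which gives a homomorphism from
the universal cover of~$H$ to~$\hat H$. On the universal cover of~$G$, it
differs from the given lift by a homomorphism into~$Z$, which must be
trivial. Hence it kills the image of $\pi_1(G)$, and descends to~$H$. So
$\alpha$ extends to a cocycle for the transitive action of~$H$. Such cocycles
come from homomorphisms of the stabilizer \cite[Prop.~4.2.13]{Z84}.
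\end{proof}

\begin{proof}[Proof of Cor.~\ref{finite}]
It suffices to bound $\dim K$. In the notation above,
$\dim K\le\dim C+\dim N$. Replace $G$ and~$H$ by their universal covers, and
$\Lambda$ by its preimage. By Cor.~\ref{super} and the ergodicity of~$E$, the
group~$N$ contains a dense homomorphic image of~$\Lambda$.

In any unitary representation of~$H$, the vectors fixed by a normal factor
of~$G$ are fixed by its normal closure, by Mautner's Lemma. If they form a
finite-dimensional space, they are therefore fixed by~$H$. In particular, the
action on $\Lambda_1\bs H$ has higher rank for every finite-index
subgroup~$\Lambda_1$ of~$\Lambda$.

Let $\chi\colon\Lambda_1\to\R$ be a homomorphism. The cocycles of the
characters $e^{is\chi}$ tend to~$1$ as $s\to0$. The proof of Lem.~\ref{local}
uses only \eqref{gap}, so it applies to the trivial cocycle into $U(1)$.
Hence, for small~$s$, the representation induced from $e^{is\chi}$ has a
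line of $G$-fixed vectors. These are $H$-fixed, so $\chi=0$.

Since $\Lambda_1$ is finitely generated, its abelianization is finite. Thus
$N^\circ$ is semisimple. By superrigidity, its adjoint group is a quotient of
the group~$H^*$ of \eqref{arith} for the lattice $\Ad\Lambda$. So
$\dim N\le\dim H^*$.
\end{proof}

The bound necessarily depends on~$\Lambda$, since arithmetic lattices over
totally real fields of large degree can be dense in compact groups of large
dimension.

\begin{eg}\label{rankone}
Let $G=\SO(n,1)^\circ$ or $\SU(n,1)$, with $n\ge2$. Some cocompact
lattice~$\Gamma$ admits a surjection $\ell\colon\Gamma\to\Z$ \cite{Mi,Ka}.
For irrational~$\theta$, put $H=G\times\T$ and
$\Lambda=\{(\gamma,\ell(\gamma)\theta)\}$. Then $M=\Lambda\bs H$ is the
suspension of the action of~$\Gamma$ on~$\T$ through $x\mapsto x+\theta$.

Let $P$ be the suspension of the action through the ergodic map
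$(x,y)\mapsto(x+\theta,y+x)$ of~$\T^2$. It is a smooth ergodic circle bundle
over~$M$. If the conclusion of Thm.~\ref{main} held, then every $s\in\T$
would lift to a bundle automorphism commuting with~$G$. This requires a
measurable solution $\phi\colon\T\to\T$ of $\phi(x+\theta)-\phi(x)=s$, which
exists only for $s\in\Z\theta$. So the conclusion fails. By
\cite[Thm.~3.1]{WZ}, the bundle~$P$ has no invariant connection.
\end{eg}

\begin{thebibliography}{99}

\bibitem{BHV} B.~Bekka, P.~de la Harpe, and A.~Valette:
\emph{Kazhdan's Property (T)}, Cambridge Univ. Press, 2008.

\bibitem{Cl} L.~Clozel: D\'emonstration de la conjecture $\tau$,
\emph{Invent. Math.} 151 (2003), 297--328.

\bibitem{Co} M.~Cowling: Sur les coefficients des repr\'esentations unitaires
des groupes de Lie simples, \emph{Lecture Notes in Math.} 739, Springer,
1979, 132--178.

\bibitem{DK} D.~Damjanovi\'c and A.~Katok: Periodic cycle functionals and
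cocycle rigidity for certain partially hyperbolic $\R^k$ actions,
\emph{Discrete Contin. Dyn. Syst.} 13 (2005), 985--1005.

\bibitem{DSVX} D.~Damjanovi\'c, R.~Spatzier, K.~Vinhage, and D.~Xu:
The Zimmer program for partially hyperbolic actions, preprint.

\bibitem{DV} D.~Drimbe and S.~Vaes: Superrigidity for dense subgroups of Lie
groups and their actions on homogeneous spaces, arXiv:2107.06159.

\bibitem{FM} D.~Fisher and G.~Margulis: Almost isometric actions,
property~(T), and local rigidity, \emph{Invent. Math.} 162 (2005), 19--80.

\bibitem{Fu} A.~Furman: A survey of measured group theory, in
\emph{Geometry, Rigidity, and Group Actions}, Univ. of Chicago Press, 2011,
296--374.

\bibitem{GN} A.~Gorodnik and A.~Nevo: \emph{The Ergodic Theory of Lattice
Subgroups}, Princeton Univ. Press, 2010.

\bibitem{Io} A.~Ioana: Cocycle superrigidity for profinite actions of
property~(T) groups, \emph{Duke Math. J.} 157 (2011), 337--367.

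\bibitem{KS} A.~Katok and R.~Spatzier: Subelliptic estimates of polynomial
differential operators and applications to rigidity of abelian actions,
\emph{Math. Res. Lett.} 1 (1994), 193--202.

\bibitem{Ka} D.~Kazhdan: Some applications of the Weil representation,
\emph{J. Analyse Math.} 32 (1977), 235--248.

\bibitem{KeS} D.~Kelmer and P.~Sarnak: Strong spectral gaps for compact
quotients of products of $\mathrm{PSL}(2,\R)$, arXiv:0808.2368.

\bibitem{KM} D.~Kleinbock and G.~Margulis: Logarithm laws for flows on
homogeneous spaces, \emph{Invent. Math.} 138 (1999), 451--494.

\bibitem{Ma} G.~A.~Margulis: \emph{Discrete Subgroups of Semisimple Lie
Groups}, Springer, 1991.

\bibitem{Mi} J.~Millson: On the first Betti number of a constant negatively
curved manifold, \emph{Ann. of Math.} 104 (1976), 235--247.

\bibitem{Ne} E.~Nelson: Analytic vectors, \emph{Ann. of Math.} 70 (1959),
572--615.

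\bibitem{Po} S.~Popa: On the superrigidity of malleable actions with spectral
gap, \emph{J. Amer. Math. Soc.} 21 (2008), 981--1000.

\bibitem{PV} S.~Popa and S.~Vaes: Cocycle and orbit superrigidity for
lattices in $\SL(n,\R)$ acting on homogeneous spaces, arXiv:0810.3630.

\bibitem{Ra} M.~S.~Raghunathan: \emph{Discrete Subgroups of Lie Groups},
Springer, 1972.

\bibitem{RHW} F.~Rodriguez Hertz and Z.~Wang: Real-analytic actions of
higher-rank lattices preserving an ergodic volume, arXiv:2611.27557.

\bibitem{VW} K.~Vinhage and Z.~J.~Wang: Local rigidity of higher rank
homogeneous abelian actions: a complete solution via the geometric method,
arXiv:1510.00848.

\bibitem{WZ} D.~Witte Morris and R.~J.~Zimmer: Ergodic actions of semisimple
Lie groups on compact principal bundles, \emph{Geom. Dedicata} 106 (2004),
11--27; arXiv:math/0205323.

\bibitem{Z76} R.~J.~Zimmer: Extensions of ergodic group actions,
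\emph{Illinois J. Math.} 20 (1976), 373--409.

\bibitem{Z84} R.~J.~Zimmer: \emph{Ergodic Theory and Semisimple Groups},
Birkh\"auser, 1984.

\end{thebibliography}
\end{document}
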